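\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\CS}{\mathcal{CS}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ret}{\operatorname{Ret}}
\newcommand{\asdim}{\operatorname{asdim}}
\parskip=\smallskipamount

\begin{document}
\title[Ending laminations and the free splitting graph]
{Ending laminations and the dimension of the free splitting graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the Gromov boundary of the free splitting graph of $F_n$,
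$n\geq 3$, with a space of laminations in the coarse Hausdorff topology.
These laminations are the orbit closures of the birecurrent lines which are
limits of axes of primitive elements and are not carried by a proper free
factor. We show that the free splitting graph, the cyclic splitting graph and
the free factor graph have asymptotic dimension at most $2n-2$, and that their
boundaries have covering dimension at most $2n-4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F_n$ be the free group of rank $n\geq 3$. The \emph{free splitting graph}
$\FS$ has a vertex for each one-edge splitting of $F_n$ over the trivial group,
and an edge for each pair of splittings with a common refinement. Admitting
infinite cyclic edge groups as well gives the \emph{cyclic splitting graph}
$\CS$. The \emph{free factor graph} $\FF$ records inclusions between conjugacy
classes of proper free factors. All three graphs are hyperbolic
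\cite{HM13,Ma14,BF14a}, and ${\rm Out}(F_n)$ acts on them by isometries.

The boundaries of $\FF$ and $\CS$ were identified with spaces of equivalence
classes of $\mathbb R$-trees by Hamenst\"adt \cite{H12}, Bestvina and Reynolds
\cite{BR15} and Horbez \cite{Ho16}. A description of $\partial\FS$ by trees is
also proposed in \cite{H12}. Bestvina, Horbez and Wade \cite{BHW20} point out,
however, that this boundary does not appear as a quotient of a subspace of the
boundary of Outer space, and they treat it as not yet understood. In this
article we determine $\partial\FS$ by means of laminations, and we use the same
tools to bound the dimension of all three graphs.

A \emph{line} is an unordered pair of distinct points of $\partial F_n$. We
realize it as a geodesic in a Cayley tree. It is \emph{carried} by a finitely
generated subgroup $A$ if both of its endpoints lie in $g\partial A$ for some
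$g\in F_n$. It is \emph{birecurrent} if each of its finite subpaths has
translates arbitrarily far out in both of its ends. This does not depend on the
basis \cite{BFH00}.

An \emph{ending lamination} for $F_n$ is the closure of the $F_n$-orbit of a
line $\ell$ with the following properties.
\begin{enumerate}
\item $\ell$ is birecurrent.
\item $\ell$ is not carried by a proper free factor.
\item $\ell$ is a limit of axes of primitive elements.
\end{enumerate}
Let $\EL$ be the set of ending laminations. Its \emph{coarse Hausdorff
topology} is generated by the sets $\{\Lambda\mid\Lambda\cap U\neq\emptyset\}$,
where $U$ is an open set of lines. Thus $\Lambda_i\to\Lambda$ if and only if
every leaf of $\Lambda$ is a limit of leaves of $\Lambda_i$.

\begin{theorem}\label{boundary}
There is an ${\rm Out}(F_n)$-equivariant homeomorphism
$\xi:\EL\to\partial\FS$. A sequence of splittings $F_n=A_i*$, with $A_i$ a free
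factor of rank $n-1$, converges to $\xi(\Lambda)$ if and only if every leaf of
$\Lambda$ is the limit of a sequence of lines $\ell_i$ carried by $A_i$.
\end{theorem}

No equivalence relation is needed. Example \ref{surface} shows that the
topology of $\partial\FS$ is not detected by convergence of trees.

A metric space $X$ has \emph{asymptotic dimension} $\asdim X\leq k$ if for each
$r$ it has a cover by uniformly bounded sets such that no set of diameter at
most $r$ meets more than $k+1$ of them. Curve graphs have finite asymptotic
dimension \cite{BeF08,BB19}. For the three graphs above, finiteness is listed
as an open problem in \cite{BHW20}.

\begin{theorem}\label{asdim}
The graphs $\FS$, $\CS$ and $\FF$ have asymptotic dimension at most $2n-2$.
\end{theorem}

\begin{theorem}\label{dim}
The boundaries $\partial\FS$, $\partial\CS$ and $\partial\FF$ have covering
dimension at most $2n-4$. Moreover,
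$\dim\partial\FS\geq n+\lfloor n/2\rfloor-3$.
\end{theorem}

The best upper bounds known to us were $2n-2$ for $\partial\FF$ and $3n-5$ for
$\partial\CS$ \cite{BHW20}, with none for $\partial\FS$. The lower bound comes
from a theorem of Gabai \cite{Ga14}. We do not determine the exact dimensions;
see the questions at the end.

Our strategy is to locate a splitting in $\FS$ by finite words. Section
\ref{unfolding} attaches two sets of words to a splitting and constructs paths
in $\FS$ by Whitehead's cut vertex move. Section \ref{returns} proves a nesting
property for these sets, in the spirit of the nesting lemma of Masur and Minsky
\cite{MM99}. Its main result is a variant of the Strong Two Over All Theorem of
Handel and Mosher \cite{HM25}, for which we give an independent proof. In
Section \ref{products} we read off Gromov products from common words, and
Theorem \ref{boundary} follows in Section \ref{proofboundary}. Section
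\ref{index} contains a counting argument which is related to the index bounds
of \cite{GaL95,CH14,BHW20}. Theorems \ref{asdim} and \ref{dim} are derived from
it in Section \ref{dimension}.

Theorem \ref{boundary} is modeled on the descriptions of the boundary of the
curve graph \cite{K99,H06} and of the arc graph \cite{P17}. For fixed points of
loxodromic automorphisms, the connection between $\partial\FS$ and filling
laminations is due to Handel and Mosher \cite{HM19}. Bestvina, Feighn and
Reynolds have announced work on $\partial\FS$, of which we know no written
account. The step from finite dimension to the bound $2n-4$ adapts an idea of
Bestvina and Mess \cite{BM91}, which was applied to curve graphs in \cite{H25}.

\section{Unfolding sequences}\label{unfolding}

In this section we construct the paths in $\FS$ with which we work. The
distance in $\FS$ is denoted by $d$. Constants depend only on $n$ unless stated
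otherwise.

A \emph{free splitting} is a nontrivial minimal simplicial $F_n$-tree with
trivial edge stabilizers. Let $e$ be an oriented edge of a free splitting and
let $x$ be a vertex. The elements $g$ for which $e$ points towards $gx$
accumulate on a clopen set $H(e)\subset\partial F_n$, called a
\emph{half-space}. Its complement is $H(\bar e)$. Collapsing all edges outside
the orbit of $e$ gives a vertex of $\FS$, the \emph{edge splitting} of $e$.

A set $Y$ \emph{cuts} a set $B$ if it meets $B$ without containing it. It
\emph{crosses} $B$ if it cuts both $B$ and its complement. It \emph{separates}
two sets if it contains one and is disjoint from the other. A vertex of $\FS$
is determined by its half-spaces, and $d(y,z)\leq 1$ if and only if no
half-space of $y$ crosses a half-space of $z$ \cite{SS00,G05}.

A free factor $A$ of rank $n-1$ determines a unique splitting $F_n=A*$, which
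we call a \emph{loop splitting}. It has distance at most one from every vertex
of $\FS$ in which $A$ is elliptic. Every vertex of $\FS$ has distance at most
one from a loop splitting.

The word \emph{tree}, without qualification, means a simplicial tree with a
free minimal action of $F_n$ and all valences at least three. It has at most
$3n-3$ orbits of edges and $2n-2$ orbits of vertices. We regard each tree as a
vertex of $\FS$ by choosing one of its edge splittings.

A \emph{path} in a tree is a nontrivial finite embedded edge path. If its first
and last edges are $e$ and $e'$, its \emph{cylinders} are $H(\bar e)$ and
$H(e')$. A line contains the path if and only if it joins these cylinders. A
\emph{word} is a path up to translation and reversal, and we say that $\alpha$
contains the word $u$ if it contains a copy of $u$. Subpaths are called
\emph{disjoint} if they have no common edge.

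\begin{definition}
For a vertex $y$ of $\FS$, let $E(y)$ be the set of paths whose two cylinders
are not separated by a half-space of $y$. Let $W(y)$ be the set of paths whose
two cylinders are both cut by one and the same half-space of $y$.
\end{definition}

This applies to paths in any tree. Both sets are invariant under $F_n$ and
closed under passing to subpaths. Subpaths of lines carried by a vertex group
of $y$ belong to $E(y)$. A set which cuts two cylinders crosses every set which
separates them, so
\begin{equation}\label{WE}
W(y)\subset E(z)\qquad\text{if }d(y,z)\leq 1.
\end{equation}

For a clopen set $Y$ and a tree $G$, let $K(Y)=K_G(Y)$ be the union of the
edges $e$ such that $Y$ crosses $H(e)$. This is a finite subtree, possibly
empty. For a half-space it is a slice of the Guirardel core \cite{G05}. The set
$W(y)$ consists of the paths in the subtrees $K(Y)$, where $Y$ is a half-space
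of $y$. Define the \emph{interior} of a path by deleting its first and last
edge. By taking a minimal subpath one obtains the following.
\begin{equation}\label{minimal}
\parbox{0.85\textwidth}{If $Y$ separates the endpoints of a line, then it
separates the cylinders of a subpath whose interior lies in $K(Y)$.}
\end{equation}

Suppose that $K_G(Y)$ is not empty. Let $a$ be an edge of $K_G(Y)$ which points
to a vertex $v$ of valence one in $K_G(Y)$. If $x\neq\bar a$ is an edge issuing
from $v$, then $Y$ does not cut $H(x)$. Split $v$ into vertices $v_1,v_2$, and
attach $x$ to $v_1$ if $H(x)\subset Y$ and to $v_2$ otherwise. Both cases
occur. Replace $a$ by edges $a_1,a_2$ with a common initial vertex which end at
$v_1,v_2$. Do this equivariantly and erase vertices of valence two. We say that
the resulting tree $G'$ is obtained by \emph{unzipping $G$ along $Y$}. We have
\[H(a_1)=H(a)\cap Y,\qquad H(a_2)=H(a)-Y,\]
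and the other half-spaces are unchanged. In particular $d(G,G')\leq 2$.

Folding $a_1$ with $a_2$ defines an equivariant surjection $f:G'\to G$ which
maps vertices to vertices. Up to translation, the only turn folded by $f$ is
$\bar a_1a_2$, and $Y$ separates its cylinders. Hence $f$ is injective on each
path or line whose cylinders or endpoints are not separated by a translate of
$Y$.

\begin{lemma}\label{unzip}
Suppose that $Y$ is a half-space of $y\in\FS$.
\begin{enumerate}
\item $f(K_{G'}(Y'))\subset K_G(Y')$ for every half-space $Y'$ of $y$.
\item $K_{G'}(Y)$ has fewer edges than $K_G(Y)$.
\item $f$ maps paths in $E(y)$ injectively to paths in $E(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue before erasing vertices. Write $H=H(a)$ and $H_i=H(a_i)$. A half-space
$Y'\subset H$ of $y$ is contained in $H_1$ or in $H_2$. Indeed, $Y$ cuts the
complement of $Y'$, because this contains $H(\bar a)$, and so $Y$ does not cut
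$Y'$.

For (1) only the edges $a_i$ have to be checked. If $Y'$ crosses $H_i$ then it
cuts $H$. If it did not cut $H(\bar a)$, then $Y'$ or its complement would lie
in $H$, hence in $H_1$ or $H_2$, and it would not cross $H_i$.

A half-space of $y$ which crosses both $H_1$ and $H_2$ would cross $Y$, and $Y$
itself crosses neither. So $f$ maps the edges of $K_{G'}(Y)$ injectively to
edges of $K_G(Y)$ other than $a$. This is (2).

For (3) let $\alpha\in E(y)$ have cylinders $B,B'$, and let $C,C'$ be the
corresponding cylinders of $f(\alpha)$. Either $B\subset C$, or up to
translation $B=H(\bar a_i)$, $C=H(\bar a)$ and $B'\subset H_i$. The same holds
at the other end, so $B'\cap C'\neq\emptyset$. Suppose that a half-space $Y'$
of $y$ contains $C'$ and is disjoint from $C$. In the first case $Y'$ is
disjoint from $B$. In the second case $Y'$ lies in $H$ and meets $H_i$, so it
lies in $H_i$ and is again disjoint from $B$. By symmetry $Y'\supset B'$, which
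contradicts $\alpha\in E(y)$.
\end{proof}

Whenever $G$ arises from $T$ by repeated unzipping, we give $G$ the metric
pulled back from $T$, whose edges have length one. The total length
${\rm vol}(G)$ of $G/F_n$ increases by at least one with each step. The next
lemma is classical \cite{Sw77,St99}.

\begin{lemma}\label{whitehead}
Let $Q<F_n$ be finitely generated and not contained in a proper free factor.
Then every nonempty proper clopen set $Y\subset\partial F_n$ cuts one of the
sets $g\partial Q$.
\end{lemma}
\begin{proof}
Suppose not, and unzip a tree $T$ along $Y$ as long as possible. In each tree
$G$ so obtained, the lines carried by $Q$ map injectively to $T$. So the
minimal $Q$-subtree of $G$ maps isometrically onto that of $T$. It meets every
orbit of edges, since $Q$ is not elliptic in an edge splitting. Hence
${\rm vol}(G)$ is bounded and the process stops with $K_G(Y)=\emptyset$. Then
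$Y$ is a union of sets $H(x)$ for edges $x$ issuing from a single vertex. So
$Y$ is a half-space of $G$ or of a blow-up of this vertex. The group $Q$ is
elliptic in the corresponding edge splitting, a contradiction.
\end{proof}

Let $T$ be a tree and let $y$ be a loop splitting with vertex group $A$. Unzip
$T$ repeatedly along a half-space $Y$ of $y$. By Lemma \ref{unzip} this ends
with a tree in which $K(Y)$ is empty. Let $G_N$ be the last tree of the process
in which every edge lies on a line carried by $A$, with $N=0$ if there is none.
We call
\[T=G_0\leftarrow G_1\leftarrow\dots\leftarrow G_N\]
the \emph{unfolding sequence} of $y$ from $T$, and we fix one for each pair
$(T,y)$. Either $G_N$ is the final tree of the process, or $A$ is elliptic in
an edge splitting of $G_N$ or of its successor. So $d(G_N,y)\leq 4$.

All compositions $G_j\to G_i$ are denoted by $f$. They are injective on the
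lines carried by $A$. So they map edges to paths, and they have at least two
\emph{gates} at each point, that is, two directions with distinct images. We
can therefore apply the theorem of Handel and Mosher \cite{HM13}, in the form
given in the appendix of \cite{BF14b} and in \cite{Ho16}.

\begin{theo}\label{HM}
The graph $\FS$ is hyperbolic. Folding paths between free splittings which are
guided by morphisms with at least two gates at each point are uniform
reparametrized quasi-geodesics in $\FS$.
\end{theo}

In particular, an unfolding sequence is uniformly Hausdorff close to any
geodesic $[T,y]$. In the next three lemmas, $G$ is a tree in the unfolding
sequence of $y$ from $T$. We use the bounded cancellation lemma
\cite[Lemma 3.1]{BFH97}: the image under $f:G\to T$ of a segment or line lies
within ${\rm vol}(G)$ of the geodesic with the same endpoints.

\begin{lemma}\label{margin}
Let $\beta=\beta_1\beta_0\beta_2$ be a path in $G$ on which $f$ is injective.
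Assume that each of $\beta_1,\beta_2$ crosses every orbit of edges at least
twice.
\begin{enumerate}
\item Every line in $T$ joining the cylinders of $\beta$ contains $f(\beta_0)$.
\item Every line in $G$ joining the cylinders of $f(\beta)$ contains $\beta_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The paths $\beta_1,\beta_2$ are longer than ${\rm vol}(G)$. A line as in (1)
passes within ${\rm vol}(G)$ of both endpoints of $f(\beta)$, which gives (1).
Let $\beta=[x,z]$. A line as in (2) contains points $x',z'$ with $f(x')=f(x)$
and $f(z')=f(z)$. The images of $[x,x']$ and $[z,z']$ stay within
${\rm vol}(G)$ of $f(x)$ and $f(z)$. So these segments miss $\beta_0$, and
$[x',z']\supset\beta_0$.
\end{proof}

\begin{lemma}\label{bridge}
Let $\alpha\in E(y)$ be a path in $T$ which contains ten disjoint copies of
$u$. Then either $u\in E(z)$ for an edge splitting $z$ of $G$, or $\alpha$
contains two disjoint copies of $f(e)$ for every edge $e$ of $G$.
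\end{lemma}
\begin{proof}
Suppose that the first alternative fails. The edges of $G$ whose half-spaces
separate the cylinders of $\alpha$ form a path $\beta$. In the same way, each
copy of $u$ defines a subpath of $\beta$, and this subpath crosses every orbit
of edges. These ten subpaths are disjoint, because the inner cylinders of two
disjoint subpaths of $\alpha$ intersect.

The cylinders of $\beta$ contain those of $\alpha$. So $\beta\in E(y)$, and $f$
is injective on $\beta$ by Lemma \ref{unzip}. By Lemma \ref{margin}(1), the
images of the six middle subpaths lie on every line joining the cylinders of
$\alpha$. The intersection of these lines is $\alpha$.
\end{proof}

\begin{lemma}\label{inherit}
Let $z$ be an edge splitting of $G$. If a path $\alpha\in W(z)$ in $T$ contains
two disjoint copies of $u$, then $u\in E(y)$.
\end{lemma}
\begin{proof}
We have $\alpha\subset K_T(H(e))$ for an edge $e$ of $G$. Let $u',u''$ be the
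two copies, in their order along $\alpha$. Suppose that their cylinders are
separated by half-spaces $Y',Y''$ of $y$. As $H(e)$ cuts all four cylinders, it
crosses $Y'$ and $Y''$. Lemma \ref{unzip}(1) yields
$f(e)\subset K_T(Y')\cap K_T(Y'')$. But $K_T(Y')$ lies on the near side of the
last edge of $u'$, and $K_T(Y'')$ lies on the far side of the first edge of
$u''$. This is a contradiction.
\end{proof}

\section{Return words}\label{returns}

We now introduce a relation between words which allows us to pass from $E(y)$
back to $W(y)$, and we show that it occurs along every long unfolding sequence.

\begin{definition}
For paths $u\subset\beta$ in a tree, let $\Ret(u,\beta)$ be the subgroup
generated by the elements $g$ with $gu\subset\beta$. Write $u\ll\alpha$ if
$\alpha$ contains ten disjoint copies of a path $\beta\supset u$ such that
$\Ret(u,\beta)$ is not contained in a proper free factor.
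\end{definition}

The relation persists if $u$ is shortened or $\alpha$ is extended. It is
preserved by a map $f$ from an unfolding sequence which is injective on
$\alpha$. The path $\beta$ crosses every orbit of edges, since otherwise
$\Ret(u,\beta)$ would be elliptic in an edge splitting.

Let $\Lambda(\alpha,u)$ be the set of all lines $\ell$ such that every subpath
of $\ell$ whose interior does not contain the word $u$ is a word of $\alpha$.

\begin{lemma}\label{connected}
If $u\ll\alpha$, then every nonempty proper clopen set $Y\subset\partial F_n$
separates the endpoints of some line in $\Lambda(\alpha,u)$.
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda(\alpha,u)$, and suppose that the indicator function
$\phi$ of $Y$ agrees at the endpoints of each line of $\Lambda$. Two of the
copies of $\beta$ in $\alpha$ point in the same direction. Repeating the
segment between them periodically gives a line $\ell\in\Lambda$ which contains
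$\beta$.

If two lines of $\Lambda$ contain a translate $hu$, we can follow the first up
to $hu$ and the second afterwards, and the resulting line is in $\Lambda$.
Hence $\phi$ takes a single value $\chi(h)$ at the endpoints of all lines of
$\Lambda$ through $hu$. If $gu\subset\beta$ then $h\ell$ contains $hu$ and
$hgu$, so $\chi(hg)=\chi(h)$. Thus $\chi$ is constant on the left cosets of
$Q=\Ret(u,\beta)$. If $h_i\to\zeta\in\partial F_n$, then suitable endpoints of
the lines $h_i\ell$ converge to $\zeta$, and $\chi(h_i)=\phi(\zeta)$ for large
$i$. So $\phi$ is constant on each set $h\partial Q$, contrary to Lemma
\ref{whitehead}.
\end{proof}

\begin{corollary}\label{nesting}
Let $v_0\ll v_1\ll\dots\ll v_k$ be words in a tree $T$ with $v_k\in E(y)$ and
$k\geq 1$.
\begin{enumerate}
\item $v_{k-1}\in W(y)$.
\item If $d(y,z)\leq r\leq k$ then $v_{k-r}\in E(z)$.
\item $d(T,y)\geq k$.
\end{enumerate}
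\end{corollary}
\begin{proof}
A half-space $Y$ of $y$ separates the endpoints of a line in
$\Lambda(v_k,v_{k-1})$. By (\ref{minimal}), this line has a subpath which is
not in $E(y)$ and whose interior lies in $K(Y)$. The subpath is not a word of
$v_k$, so its interior contains $v_{k-1}$. This is (1), and (2) follows from
(1) and (\ref{WE}) by induction. The word $v_1$ crosses every orbit of edges,
so it is not in $E(z)$ for an edge splitting $z$ of $T$. Hence (2) implies (3).
\end{proof}

To produce such chains we need the following lemma. Put $M=2n(n+1)$.

\begin{lemma}\label{labels}
Let $S_0\leftarrow\dots\leftarrow S_M$ be free splittings with at most $2n-2$
orbits of vertices, with equivariant maps which send vertices to vertices and
edges to nontrivial edge paths. Suppose that their edges are labeled
equivariantly by vertices of a free splitting $S$, so that each edge has the
same label as all edges in its image. Then for some $j$, refinements of $S_j$
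and $S_{j+1}$ have a common edge splitting.
\end{lemma}
\begin{proof}
Replace each vertex $v$ of $S_j$ by the convex hull $C_v\subset S$ of the
labels of the edges at $v$, and attach each of these edges at its label. This
gives an $F_n$-tree $U_j$ with trivial edge stabilizers which collapses to
$S_j$. It is minimal, because $S_j$ is minimal and $U_j$ is the convex hull of
the old edges. Call $v$ \emph{singular} if $C_v$ is not a point. Singular
vertices exist, since otherwise all labels would be equal and $F_n$ would fix a
vertex of $S$.

The map $S_{j+1}\to S_j$ lifts to an equivariant map $U_{j+1}\to U_j$. If $v$
maps to $v'$, the lift is the inclusion $C_v\subset C_{v'}$ on $C_v$. It sends
an old edge to a path of old edges, because consecutive edges of the image have
the same label. By minimality the lift is onto. So the singular vertices of
$S_{j+1}$ map onto the singular vertices of $S_j$.

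Let $k_j\leq 2n-2$ be the number of orbits of singular vertices of $S_j$, and
let $r_j\leq n$ be the sum over these orbits of the ranks of the stabilizers.
Then $k_{j+1}\geq k_j$. If equality holds, the orbits correspond bijectively.
Since vertex stabilizers are free factors, we then have $r_{j+1}\leq r_j$, with
equality only if corresponding stabilizers coincide. By the choice of $M$,
there is some $j$ with $(k_j,r_j)=(k_{j+1},r_{j+1})$. For this $j$ the map is a
bijection on singular vertices. A new edge of $U_j$ then has exactly one
preimage in $U_{j+1}$, and these two edges have the same half-spaces.
\end{proof}

\begin{proposition}\label{return}
There is an integer $\Theta\geq 10$ with the following property. If $G_i,G_j$
belong to an unfolding sequence, $i<j$ and $d(G_i,G_j)\geq\Theta-1$, then $G_j$
has an edge $b$ such that $e\ll f(b)$ for every edge $e$ of $G_i$.
\end{proposition}
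\begin{proof}
Consider the first trees after $G_i$ whose distance from $G_i$ is at least
$10,20,30,\dots$. Their mutual distances are at least $9$. Number the edge
orbits of each of them. Color a pair of these trees by their numbers of edge
orbits, together with the relation which records which orbits occur in the
image of which. Put $L=M+10$. If $\Theta$ is large, Ramsey's theorem gives
trees $\Delta_0\leftarrow\dots\leftarrow\Delta_{2L}$ between $G_i$ and $G_j$
all of whose pairs have the same color.

Write $s\succ t$ if the image of orbit number $s$ crosses orbit number $t$.
This relation is transitive. As the maps are onto, for each $t$ there is some
$s\succ t$. So there is a number $t_0\succ t_0$ such that $s\succ t_0$ implies
$t_0\succ s$. Call the edges with numbers $s\succ t_0$ \emph{top} edges. The
image of a top edge crosses every orbit of top edges, and the image of any
other edge contains no top edge.

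Let $e_0$ be a top edge of $\Delta_0$. Let $\beta\supset e_0$ be the image in
$\Delta_0$ of a top edge of $\Delta_{M+2}$. We claim that $\Ret(e_0,\beta)$ is
not contained in a proper free factor. Otherwise it fixes a vertex $w$ of a
free splitting $S$. If $x$ is a top edge of $\Delta_k$ with $1\leq k\leq M+1$,
its image in $\Delta_0$ contains a translate $ge_0$, and we label $x$ by $gw$.
This does not depend on $g$, because a translate of the image of $x$ lies in
$\beta$. After collapsing all other edges of $\Delta_1,\dots,\Delta_{M+1}$,
Lemma \ref{labels} applies. It gives $d(\Delta_k,\Delta_{k+1})\leq 4$ for some
$k$, which is impossible. The claim follows.

The images of the top edge orbits of $\Delta_{k+1}$ together cross each top
orbit of $\Delta_k$ at least twice, for otherwise the two trees would share an
edge splitting. So a single top edge of $\Delta_{k+2}$ crosses it at least
twice. Hence the image in $\Delta_0$ of a top edge $e_1$ of $\Delta_L$ contains
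sixteen disjoint copies of $\beta$. In particular $e_0\ll f(e_1)$, and the
images of $e_1$ in $\Delta_0$ and in $G_i$ cross every orbit of edges.

The same argument for $\Delta_L,\dots,\Delta_{2L}$ shows that
$e_1\ll f(e_2)$ in $\Delta_L$ for a top edge $e_2$ of $\Delta_{2L}$. Now take
for $b$ an edge of $G_j$ whose image contains $e_2$.
\end{proof}

\section{Words and Gromov products}\label{products}

Let $T$ be a tree and let $y$ be a loop splitting. Put $\Gamma_0(y)=T$. For
$m\geq 1$, let $\Gamma_m(y)$ be the first tree in the unfolding sequence of $y$
whose distance from $T$ is at least $m\Theta$. It exists if
$d(T,y)\geq(m+1)\Theta$, and its edge splittings have distance at most
$m\Theta+2$ from $T$. Let $b_m$ be an edge of $\Gamma_m(y)$ given by
Proposition \ref{return} for the map $\Gamma_m(y)\to\Gamma_{m-1}(y)$, and let
$u_m(y)$ be its image in $T$. Then
\[u_1(y)\ll u_2(y)\ll\cdots .\]
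The word $u_m(y)$ has length at least $10^{m-1}$, and it lies on a line carried
by the vertex group of $y$. We show that it is shared by exactly those
splittings which fellow travel with $y$ for a distance of about $m\Theta$.
Gromov products based at $T$ are denoted by $(\,\cdot\mid\cdot\,)_T$.

\begin{lemma}\label{transport}
There is a number $k_0$ with the following property. Let
$v_0\ll\dots\ll v_{k_0}$ be words in $T$ with $v_{k_0}\in E(y)$. Assume that
$u_m(y)$ is at least as long as $v_{k_0}$. Then $v_0\in W(y')$ for all
$y'\in\FS$ with $(y\mid y')_T\geq m\Theta$.
\end{lemma}
\begin{proof}
The word $v_{k_0}$ cannot contain two disjoint copies of $u_m(y)$. So by Lemma
\ref{bridge}, $v_{k_0-1}\in E(z)$ for an edge splitting $z$ of $\Gamma_m(y)$.
Let $y''$ be a loop splitting with $d(y',y'')\leq 1$. By Theorem \ref{HM}, some
tree in the unfolding sequence of $y''$ has an edge splitting $z'$ with
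$d(z,z')\leq r$, where $r$ is a constant. Put $k_0=r+5$. Corollary
\ref{nesting} gives $v_3\in W(z')$, Lemma \ref{inherit} gives $v_2\in E(y'')$,
and Corollary \ref{nesting} gives $v_0\in W(y')$.
\end{proof}

\begin{proposition}\label{shadow}
There is an integer $c\geq 1$ such that the following holds for every tree $T$,
every loop splitting $y$, every $y'\in\FS$ and every $m\geq 1$.
\begin{enumerate}
\item If $(y\mid y')_T\geq(m+c)\Theta$ then $u_m(y)\in W(y')$.
\item If $u_m(y)\in E(y')$ then $(y\mid y')_T\geq(m-c)\Theta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Lemma \ref{transport}, applied to $u_m(y)\ll\dots\ll u_{m+k_0}(y)$, shows (1)
with $c=k_0+1$.

For (2) put $c_0=2\Theta+8$. We may assume that $m>c_0$. Let
$G=\Gamma_{m-c_0}(y)$, and for $m-c_0<l\leq m$ let $v_l$ be the image of $b_l$
in $G$. These words form a chain for $\ll$, and $f:G\to T$ is injective on each
of them. Apply Lemma \ref{margin}(2) to $v_m$ and a middle copy of $v_{m-1}$.
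It shows that the cylinders of this copy contain the cylinders of $u_m(y)$.
Therefore $v_{m-1}\in E(y')$, and $v_{m-2}\in E(y'')$ for a loop splitting
$y''$ with $d(y',y'')\leq 1$.

We claim that $(y''\mid T)_G<(k_0+3)\Theta$. Suppose not. Consider the
unfolding sequence of $y''$ \emph{from $G$}, with its tree $\Gamma'_2$ and its
word $u'_2$. By (1) we have $u'_2\in W(o)\subset E(o)$, where $o$ is the edge
splitting which represents $T$.

By Corollary \ref{nesting}(3), $v_{m-3}\in E(z)$ implies
$d(G,z)\geq c_0-4>2\Theta+2$. So $v_{m-3}\notin E(z)$ for all edge splittings
$z$ of $\Gamma'_2$, and Lemma \ref{bridge} shows that $v_{m-2}$ contains
$u'_2$. Hence $f:G\to T$ is injective on $u'_2$. The path $u'_2$ has ten
disjoint subpaths each of which crosses every orbit of edges of $G$. The image
of a middle one crosses every orbit of edges of $T$. By Lemma \ref{margin}(1),
a half-space of $o$ separates the cylinders of $u'_2$. This contradicts
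$u'_2\in E(o)$ and proves the claim.

By the claim, $G$ is uniformly close to a geodesic $[T,y']$. It is also
uniformly close to $[T,y]$, and $d(T,G)\geq(m-c_0)\Theta$. This gives (2) after
enlarging $c$.
\end{proof}

\begin{corollary}\label{compare}
Let $y,y'$ be loop splittings with $(y\mid y')_T\geq(m+2c+3)\Theta$. Then
$u_{m+c+3}(y')$ contains the image in $T$ of every edge of $\Gamma_m(y)$.
\end{corollary}
\begin{proof}
By Proposition \ref{shadow}, $u_{m+c+3}(y')\in E(y)$, and
$u_{m+c+2}(y')\in E(z)$ implies $d(T,z)\geq(m+2)\Theta$. So the first
alternative in Lemma \ref{bridge} fails for $\Gamma_m(y)$.
\end{proof}

\section{The boundary of the free splitting graph}\label{proofboundary}

From now on $T$ is the Cayley tree of a fixed basis, and Gromov products are
based at $T$. The words of a lamination are the words in $T$ which occur in its
leaves. The sets $\{\Lambda\mid u\text{ is a word of }\Lambda\}$ form a basis
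for the topology of $\EL$.

Let $\Lambda\in\EL$ be the orbit closure of a line $\ell$ as in the
introduction.

\begin{lemma}\label{chain}
There are subpaths $v_0\subset v_1\subset\cdots$ of $\ell$ with union $\ell$
such that $v_k\ll v_{k+1}$ for all $k$.
\end{lemma}
\begin{proof}
Let $u\subset\ell$ be a path. As $\beta\supset u$ exhausts $\ell$, the smallest
free factor containing $\Ret(u,\beta)$ increases, so it is eventually equal to
a fixed free factor $A$. By birecurrence, both endpoints of $\ell$ are limits
of elements $g$ with $gu\subset\ell$. So $\ell$ is carried by $A$, and $A=F_n$.
Using birecurrence once more, $u\ll\alpha$ for every sufficiently large subpath
$\alpha$ of $\ell$.
\end{proof}

Put $X_k=\{y\in\FS\mid v_k\in E(y)\}$. These sets decrease. As $v_k$ lies on
the axis of a primitive element, there is a loop splitting $y_k\in X_k$ whose
vertex group carries a line $\ell_k\supset v_k$.

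\begin{lemma}\label{shrink}
\begin{enumerate}
\item If $k\geq(m+1)\Theta$ and $y\in X_k$ is a loop splitting, then $v_k$
contains $u_m(y)$.
\item There is a point $\xi(\Lambda)\in\partial\FS$ such that
$\inf\{(y\mid\xi(\Lambda))\mid y\in X_k\}\to\infty$ as $k\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Corollary \ref{nesting}(3), $d(T,y)\geq k$, and $v_{k-1}\notin E(z)$ for the
edge splittings $z$ of $\Gamma_m(y)$. So (1) follows from Lemma \ref{bridge}.
By (1) and Proposition \ref{shadow}(2), $(y_k\mid y')\geq(m-c)\Theta$ for all
$y'\in X_k$ if $k\geq(m+1)\Theta$. This implies (2).
\end{proof}

The point $\xi(\Lambda)$ does not depend on $\ell$ or on the chain, because
every word of $\Lambda$ is contained in some $v_k$. The next lemma shows that
it determines $\Lambda$.

\begin{lemma}\label{recover}
For every word $u$ of $\Lambda$ there are numbers $m'$ and $R$ such that
$u_{m'}(y')$ contains $u$ for all loop splittings $y'$ with
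$(y'\mid\xi(\Lambda))\geq R$.
\end{lemma}
\begin{proof}
The lengths of the unfolding sequences of the $y_i$ tend to infinity, and a
tree can be unzipped in only finitely many ways. So there is an infinite
sequence $T=G_0\leftarrow G_1\leftarrow\cdots$ such that, along a subsequence,
each initial segment belongs to the unfolding sequence of $y_i$ for all large
$i$. Since $\ell_i\to\ell$, each map $G_k\to T$ is injective on $\ell$.

We claim that $u$ is contained in the image of an edge of some $G_k$. Suppose
not. Let $V_k\subset\ell\subset T$ be the image of the set of vertices of $G_k$
on $\ell$. Then $V_{k+1}\subset V_k$, and each copy of $u$ in $\ell$ meets
every $V_k$. So $V=\bigcap_kV_k$ is unbounded in both ends of $\ell$. A segment
between consecutive points of $V$ is the image of a single edge of $G_k$ for
all large $k$. Hence these segments have at most $3n-3$ different lengths. Let
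$L$ be the largest.

Let $D_k\subset G_k/F_n$ be the union of the edges of length at most $L$. As
${\rm vol}(G_k)\to\infty$, this is a proper subgraph for large $k$. Each finite
subpath of $\ell$ lifts to $D_k$ for all large $k$. Up to isomorphism there are
only finitely many maps $D_k\to T/F_n$, so one of them, $D\to T/F_n$, occurs
for infinitely many $k$. All finite subpaths of $\ell$ lift to $D$, and
therefore $\ell$ does. Then $\ell$ is carried by the fundamental group of a
component of $D$, which is a proper free factor. This contradiction proves the
claim.

Choose $m$ so large that $\Gamma_m(y_i)$ comes after this tree $G_k$ for all
large $i$ in the subsequence. Then $u$ lies in the image of an edge of
$\Gamma_m(y_i)$. Fix such an $i$ for which $(y_i\mid\xi(\Lambda))$ is large
compared to $(m+2c+3)\Theta$. The lemma follows from Corollary \ref{compare},
with $m'=m+c+3$.
\end{proof}

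\begin{proof}[Proof of Theorem \ref{boundary}]
If $v_k$ is a word of $\Lambda'\in\EL$, then $\xi(\Lambda')$ is a limit of
points of $X_k$. By Lemma \ref{shrink}(2), the map $\xi$ is continuous.

Let $u$ be a word of $\Lambda$, with $m',R$ as in Lemma \ref{recover}. Let
$\Lambda'\in\EL$ be such that $\xi(\Lambda')$ is sufficiently close to
$\xi(\Lambda)$. Lemma \ref{shrink}, applied to $\Lambda'$, gives a loop
splitting $y'$ with $(y'\mid\xi(\Lambda))\geq R$ such that $u_{m'}(y')$ is a
word of $\Lambda'$. So $u$ is a word of $\Lambda'$. This shows that $\xi$ is
injective and that its inverse is continuous.

To see that $\xi$ is onto, let $\eta\in\partial\FS$ and put $m_i=i(c+4)$.
Choose loop splittings $y_i\to\eta$ with
$(y_i\mid y_{i+1})\geq(m_i+2c+5)\Theta$, and let $v_i=u_{m_i}(y_i)$. By
Corollary \ref{compare}, $v_i$ is contained in $u_{m_{i+1}-1}(y_{i+1})$, so
$v_i\ll v_{i+1}$. Place $v_i$ as one of the middle copies in $v_{i+1}$. The
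union is a birecurrent line $\ell$. If it were carried by a proper free factor,
all $v_i$ would lie in $E(z)$ for a single $z$, contrary to Corollary
\ref{nesting}(3).

Each $v_i$ lies on a line carried by a free factor $A$ of rank $n-1$, hence on
the axis of an element $a$ of a conjugate of $A$. We may assume that $a\in A$
and write $F_n=A*\langle t\rangle$. For large $k$, the axis of the primitive
element $ta^k$ contains the word $v_i$. So the orbit closure $\Lambda$ of
$\ell$ is an ending lamination. Since $v_i\in E(y_i)$, we have
$\xi(\Lambda)=\eta$.

Finally, let $y_i$ be loop splittings with vertex groups $A_i$. If
$y_i\to\xi(\Lambda)$, then by Lemma \ref{recover} every word of $\Lambda$ lies
on a line carried by $A_i$ for all large $i$. Conversely, this condition
implies that $y_i$ eventually belongs to each $X_k$, so $y_i\to\xi(\Lambda)$.
This characterization does not involve $T$, and hence $\xi$ is equivariant.
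\end{proof}

\begin{example}\label{surface}
Let $\Sigma$ be a compact orientable hyperbolic surface with nonempty geodesic
boundary and $\pi_1(\Sigma)=F_n$. Let $\lambda$ be a minimal geodesic
lamination in its interior such that each component of $\partial\Sigma$ lies in
a crown of $\Sigma-\lambda$. We check that $\lambda\in\EL$.

The leaves of $\lambda$ are birecurrent by minimality. They are limits of
nonperipheral simple closed curves. Such a curve misses an essential arc, so it
lies in a proper free factor, and its axis is a limit of primitive axes as in
the proof above. Now let $\phi$ be a locally constant function on
$\partial F_n$ which agrees at the endpoints of each leaf. The endpoints of a
lift of a boundary curve are the two limits of a chain of consecutively
asymptotic leaves, so $\phi$ agrees at them too. Identifying all these pairs
turns $\partial F_n$ into a circle, so $\phi$ is constant. Applied to
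half-spaces, this shows that $\lambda$ is not carried by a proper free factor.

In particular, the ending lamination space of $\Sigma$, with its coarse
Hausdorff topology \cite{H06}, embeds in $\partial\FS$.

Now let $\Sigma$ have one boundary component and genus at least two. Let
$\gamma$ be a nonseparating curve, and let $\lambda$ be a minimal measured
lamination which fills $\Sigma-\gamma$. Choose measured laminations $\mu_i$
which fill $\Sigma$ and are very close to $\gamma+\frac1i\lambda$. Then
$\mu_i\to\lambda$ in $\EL=\partial\FS$. The trees dual to $\mu_i$, on the other
hand, converge to the simplicial tree dual to $\gamma$.
\end{example}

\section{An index inequality}\label{index}

The purpose of this section is to select from each splitting one word, in such
a way that splittings with large Gromov product select at most $2n-2$ different
words.

Fix a set of words in $T$, called \emph{deep}, such that any word containing a
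deep word is deep. Fix also a well-ordering of the reduced words in the basis.
An oriented edge $e'\neq e$ lies \emph{beyond} $e$ if $H(e')\subset H(e)$.

Suppose that $W(y)$ contains a deep word. Choose a half-space $Y$ of $y$ and an
oriented edge $a$ such that $K(Y)$ contains a deep path starting with $a$, but
none starting with an edge beyond $a$. This is possible since $K(Y)$ is finite.
Let $p(y)$ be the least reduced word spelled by a deep path in $K(Y)$ starting
with $a$.

\begin{proposition}\label{count}
Let $w\ll\alpha$, where $w$ contains two disjoint deep words. Then $p$ takes at
most $2n-2$ values on the set $\{y\mid\alpha\in E(y)\}$.
\end{proposition}
\begin{proof}
By Corollary \ref{nesting}, $p$ is defined on this set. Let $y_1,\dots,y_k$ be
elements of it with distinct values, and let $(Y_i,a_i)$ be the chosen pairs.
Put $\Lambda=\Lambda(\alpha,w)$.

We first show that $Y_i$ does not separate the endpoints of a line
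$\ell\in\Lambda$ if both lie in $H(a_i)$. The segment $\ell\cap K(Y_i)$ is a
union of at most two paths which start with edges beyond $a_i$. Neither is
deep, so the segment does not contain $w$. If $Y_i$ separated the endpoints of
$\ell$, then (\ref{minimal}) would give a word of $\alpha$ which is not in
$E(y_i)$.

For an oriented edge $e$, let $\mathcal A_e$ be the algebra of rational valued
functions on $H(e)$ generated by the constants and by the indicator functions
of those translates $gY_i$ for which $e$ lies beyond $ga_i$. Such a translate
cuts $H(e)$ only if $e\subset gK(Y_i)$. So $\mathcal A_e$ consists of the
functions which are constant on the cells of a finite clopen partition $P_e$ of
$H(e)$. The construction is equivariant, and each $\phi\in\mathcal A_e$ has the
following properties.
\begin{enumerate}
\item[(a)] If $e'$ lies beyond $e$, then $\phi$ restricts to an element of
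$\mathcal A_{e'}$.
\item[(b)] $\phi$ agrees at the endpoints of each line of $\Lambda$ with both
endpoints in $H(e)$.
\item[(c)] $\phi$ is constant on the terminal cylinder of each deep path
starting with $e$.
\end{enumerate}
Let $\mathcal B_e\supset\mathcal A_e$ be the vector space of all functions on
$H(e)$ which satisfy (a) and (b). The indicator function $\phi_i$ of $Y_i$ on
$H(a_i)$ belongs to $\mathcal B_{a_i}$.

Fix a vertex $v$, and translate the pairs $(Y_i,a_i)$ so that all $a_i$ point
to $v$. The functions $\phi_i$ with $a_i=e$ are linearly independent modulo
$\mathcal A_e$. Indeed, in a nontrivial linear combination consider the term
for which $p(y_i)$ is least. On the terminal cylinder of the path from $e$
which spells $p(y_i)$, this term is not constant and all other terms are. By
(c), the combination is not in $\mathcal A_e$. Summing over the $2n$ edges $e$
issuing from $v$, we obtain
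\begin{equation}\label{sum}
k\leq\sum_e\dim\mathcal B_{\bar e}-\sum_e\dim\mathcal A_{\bar e}
=\sum_e\dim\mathcal B_{\bar e}-N,\qquad N=\sum_e|P_e|.
\end{equation}
The equality holds because the edges $e$, and also the edges $\bar e$,
represent each orbit of oriented edges once.

Let $\Omega$ be the graph whose vertices are the $N$ cells of the partitions
$P_e$, with two distinct cells adjacent if a line of $\Lambda$ joins them. It
is connected by Lemma \ref{connected}. By (b), no two cells of the same $P_e$
are adjacent. The dimension of $\mathcal B_{\bar e}$ is the number of
components of $\Omega-P_e$. Let $\deg$ denote the valence in a spanning tree of
$\Omega$. Removing $P_e$ from this spanning tree leaves
$1+\sum_{x\in P_e}(\deg x-1)$ components. Hence
\[\sum_e\dim\mathcal B_{\bar e}\leq 2n+\sum_{x\in\Omega}(\deg x-1)
=2n+2(N-1)-N=N+2n-2.\]
Together with (\ref{sum}) this gives $k\leq 2n-2$.
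\end{proof}

Call a hyperbolic graph $\cG$ a \emph{quotient of $\FS$} if there is a coarsely
surjective, coarsely Lipschitz map $\pi:\FS\to\cG$ which sends each geodesic
uniformly Hausdorff close to a geodesic between the images of its endpoints.
The graph $\FS$ is a quotient of itself. Kapovich and Rafi
\cite[Theorem 1.1]{KR14} show that $\FF$ is a quotient. Mann \cite{Ma14} proves
hyperbolicity of $\CS$ by their criterion, whose conclusion is that $\CS$ is a
quotient.

From here on $\cG$ is any quotient of $\FS$, and constants may depend on it.
Write $\langle y\mid y'\rangle$ for the Gromov product of $\pi y$ and $\pi y'$
based at $\pi T$.

\begin{proposition}\label{cover}
There is a number $C$ such that for every $R\geq 0$ there is a map $p_R$,
defined on $\{y\mid\langle y\mid y\rangle\geq R+C\}$, with the following
properties.
\begin{enumerate}
\item If $p_R(y)=p_R(y')$ then $\langle y\mid y'\rangle\geq R$.
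\item If $\langle y\mid y'\rangle\geq R+C$ for all $y,y'$ in a set
$\mathcal Y$, then $p_R$ takes at most $2n-2$ values on $\mathcal Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Declare a word $u$ to be deep if $\langle y\mid y'\rangle\geq R$ whenever
$u\in W(y)\cap W(y')$, and let $p_R$ be the corresponding map $p$. As $p(y)$ is
a deep word in $W(y)$, property (1) holds.

Let $\mathcal Y$ be as in (2), and let $x$ be a loop splitting within distance
one of an element of $\mathcal Y$. Let $\gamma$ be a geodesic from $T$ to $x$,
and let $h(t)$ be the distance from $\pi T$ to $\pi\gamma(t)$. The function $h$
is coarsely Lipschitz. The map $\pi$ coarsely preserves geodesics, and hence
centers of triangles. So there is a constant $C_0$ with
\[h(s)\leq h(t)+C_0\quad(s\leq t),\qquad
|\langle x\mid y\rangle-h((x\mid y))|\leq C_0\quad(y\in\FS).\]
Let $\delta$ be a hyperbolicity constant for the Gromov product of $\cG$. Let
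$t$ be the least integer with $h(t)\geq R+2C_0+\delta$, which exists if $C$ is
large. Put $m=\lceil t/\Theta\rceil+c$. For $s\leq(m+2+c)\Theta$, the value
$h(s)$ exceeds $R$ by at most a constant. So if $C$ is large enough,
independently of $R$, we have $(x\mid y)\geq(m+2+c)\Theta$ for all
$y\in\mathcal Y$. By Proposition \ref{shadow}(1), $u_{m+2}(x)\in W(y)$ for all
$y\in\mathcal Y$.

If $u_m(x)\in W(z)$ then $(x\mid z)\geq t$ by Proposition \ref{shadow}(2), and
hence $\langle x\mid z\rangle\geq R+\delta$. So $u_m(x)$ is deep. Now apply
Proposition \ref{count} with $w=u_{m+1}(x)$ and $\alpha=u_{m+2}(x)$. This
proves (2). The case $\mathcal Y=\{y\}$ shows that $p_R$ is defined on the
stated set.
\end{proof}

\section{Dimension bounds}\label{dimension}

We prove the upper bounds in Theorems \ref{asdim} and \ref{dim} for every
quotient $\cG$ of $\FS$.

\begin{proof}[Proof of Theorem \ref{asdim}]
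Choose for each point of $\cG$ a splitting whose image is uniformly close to
it. After enlarging $C$, Proposition \ref{cover} then holds for points of
$\cG$, with $R-C$ in place of $R$ in conclusion (1).

Fix $D$ and $r$, and consider the annulus of all points whose distance from
$\pi T$ lies in $[s,s+D]$. If $s<r+C$, its diameter is at most $2(D+r+C)$.
Otherwise put $R=s-r-C$. The fibers of $p_R$ cover the annulus by sets of
diameter at most $2(D+r+2C)$. In a subset of the annulus of diameter at most
$r$, all Gromov products are at least $R+C$. So such a subset meets at most
$2n-2$ fibers. Thus the annuli of width $D$ have asymptotic dimension at most
$2n-3$, uniformly in $s$.

The Hurewicz theorem of Bell and Dranishnikov \cite{BD06} states the following.
Let $X\to Y$ be a Lipschitz map on a geodesic space, such that for each radius
the preimages of the balls of this radius have asymptotic dimension at most $k$
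uniformly. Then $\asdim X\leq k+\asdim Y$. Applied to the distance from
$\pi T$, it gives $\asdim\cG\leq 2n-2$.
\end{proof}

To pass to the boundary we use the following construction. Write $I=[0,1]$.

\begin{lemma}\label{cone}
There is a number $C_1$ such that for every open cover $\mathcal U$ of
$\partial\cG\times I$ and every $D>0$ there is a map
$q:\partial\cG\times I\to\cG$ with the following properties.
\begin{enumerate}
\item Each point has a neighborhood whose image has diameter at most $C_1$.
\item The preimage of each set of diameter at most $D$ lies in a member of
$\mathcal U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\varrho$ be a visual metric on $\partial\cG$, and give the product the
maximum metric. Since $I$ is compact, there is a $1$-Lipschitz function
$r:\partial\cG\to(0,1]$ such that the ball of radius $2r(\eta)$ about any point
$(\eta,t)$ lies in a member of $\mathcal U$. For each $\eta$ choose a
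quasi-geodesic ray $\gamma_\eta$ from $\pi T$ to $\eta$, with multiplicative
constant one and uniform additive constant. For a large number $J$ put
\[q(\eta,t)=\gamma_\eta\bigl(J(1+t)/r(\eta)\bigr).\]
The parameter depends continuously on $(\eta,t)$, so (1) follows from
hyperbolicity.

Suppose that $q(\eta,t)$ and $q(\eta',t')$ have distance at most $D$, and write
$r=r(\eta)$. There is a number $D'$ depending only on $D$ such that the two
parameters differ by at most $D'$, and such that the Gromov product of $\eta$
and $\eta'$ is at least $J/r-D'$. If $J$ is large in terms of $D$, it follows
that $\varrho(\eta,\eta')\leq r^2/4$. Then $|r(\eta')-r|\leq r^2/4$, and
\[|t-t'|\leq D'r(\eta')/J+2|r(\eta')-r|/r\leq r\]
for $J\geq 4D'$. This gives (2).
\end{proof}

Let $cv$ be unprojectivized Outer space. Define $\rho:cv\to\cG$ by applying
$\pi$ to the underlying tree. The spine of Outer space is a simplicial complex
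of dimension $2n-3$, and the retraction onto it maps a tree into a simplex
spanned by its collapses \cite{CV86}. Pulling back the open stars of vertices
gives an open cover $\mathcal O$ of $cv$ of multiplicity at most $2n-2$, whose
members have uniformly bounded images under $\rho$.

\begin{lemma}\label{fill}
For each $D$ there is a number $D'$ with the following property. A continuous
map from a sphere to $cv$ whose image under $\rho$ has diameter at most $D$
extends to a map of the ball whose image under $\rho$ has diameter at most
$D'$.
\end{lemma}
\begin{proof}
We use Skora's deformation. By \cite[Section 3]{GL07}, a morphism between
metric simplicial $F_n$-trees determines a canonical folding path of simplicial
trees, which depends continuously on the morphism and on the time. If the
morphism has at least two gates at each point, all trees on the path are
minimal.

Choose a basis $x_1,\dots,x_n$ whose rose is a collapse of a tree in the image
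of the sphere. For $S\in cv$, let $P(S)$ be the center of the tripod spanned by
the two fixed points of $x_1$ and the attracting fixed point of $x_2$. Map the
Cayley tree of the basis equivariantly to $S$ by sending $1$ to $P(S)$, and
pull back the edge lengths. This morphism depends continuously on $S$. It has
at least two gates at each point, because $P(S)$ lies on the axis of $x_1$.

The canonical folding paths deform the sphere into the contractible set of all
metrics on the rose. By Theorem \ref{HM} and the definition of a quotient,
their images under $\rho$ stay uniformly close to geodesics of $\cG$ whose
length is bounded in terms of $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dim}]
Put $Z=\partial\cG\times I$ and let $\mathcal U$ be an open cover of $Z$. By
Theorem \ref{asdim}, $\cG$ has a cover of multiplicity at most $2n-1$ by sets
of diameter at most some number $D$, such that every set of diameter at most
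$C_1$ lies in a member. Let $q$ be given by Lemma \ref{cone}. The interiors of
the preimages of the members form an open cover of $Z$ which refines
$\mathcal U$. Hence $\dim Z\leq 2n-2$.

Now take $q$ for a larger number $D$, to be fixed below. Since $Z$ is
metrizable of dimension at most $2n-2$, it has a locally finite open cover of
multiplicity at most $2n-1$ by sets $V$ for which $q(V)$ has diameter at most
$C_1$. Map the vertex $V$ of the nerve to a point of $cv$ whose image under
$\rho$ is uniformly close to $q(V)$. Extend this map over the nerve with Lemma
\ref{fill}, one skeleton at a time. At most $2n-2$ steps are needed. With a
partition of unity we obtain a continuous map $\Phi:Z\to cv$ such that
$\rho\circ\Phi$ is within distance $C_2$ of $q$, where $C_2$ depends neither on
$\mathcal U$ nor on $D$.

Choose $D$ larger than $2C_2$ plus the diameter of $\rho(O)$ for every
$O\in\mathcal O$. Then $\Phi^{-1}(\mathcal O)$ is an open cover of multiplicity
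at most $2n-2$ which refines $\mathcal U$. So $\dim Z\leq 2n-3$. By a theorem
of Morita \cite{Mo53}, $\dim(X\times I)=\dim X+1$ for every nonempty metrizable
space $X$. Therefore $\dim\partial\cG\leq 2n-4$.

For the lower bound, let $\Sigma$ have genus $g=\lfloor n/2\rfloor$ and
$b=n+1-2g$ boundary components. Gabai \cite{Ga14} shows that its ending
lamination space has dimension at least $3g+b-4=n+g-3$. By Example
\ref{surface}, this space embeds in $\partial\FS$.
\end{proof}

The first paragraph of this proof and Morita's theorem also show that
$\asdim\cG\geq\dim\partial\cG+1$. Hence
\[n+\lfloor n/2\rfloor-2\leq\asdim\FS\leq 2n-2.\]
We have not been able to close the remaining gaps, and we end with two
questions.

\medskip\noindent
{\bf Question 1:} Is $\dim\partial\FS=2n-4$? This number is one less than the
virtual cohomological dimension of ${\rm Out}(F_n)$. In rank two it is the
dimension of the boundary of the Farey graph.

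\medskip\noindent
{\bf Question 2:} Is the asymptotic dimension of $\FS$ and $\FF$ equal to
$2n-3$? The fillings in Lemma \ref{fill} have no uniform Lipschitz bound, so
the argument which lowers the dimension of the boundary does not apply to the
graphs themselves.

\end{document}
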